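\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathop{\mathbf{E}}}
\renewcommand{\Pr}{\mathop{\mathbf{Pr}}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cY}{\mathcal Y}
\newcommand{\val}{\mathrm{val}}\newcommand{\cut}{\mathrm{cut}}

\begin{document}
\title{Streaming Refutations and a Lower Bound for\\ Ruling Out Large Planted Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a method for proving that short proofs cannot certify even a very weak upper bound on the clique number of a random graph. It applies to dag-like proofs whose lines can be evaluated in one pass over a candidate clique, using a finite control and one real accumulator. Such proofs include general resolution, cutting planes with arbitrary coefficients, OBDD proofs in a fixed variable order, and combinations of these with Gaussian elimination.

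The clique number of $G(n,1/2)$ is about $2\log n$. We show that ruling out a $k$-clique requires size $n^{\Omega(\log n/\log^5(2k/\log n))}$. This is superpolynomial for every $k\le 2^{o(\log^{1/5}n)}$, and is $n^{(\log n)^{1-o(1)}}$ for polylogarithmic $k$. For small $\alpha$, the clique number of $G(n,1-n^{-\alpha})$ is $n^{\alpha+o(1)}$, and we show that ruling out a clique of size $n^{c\sqrt\alpha}$ requires exponential size. The bounds are unconditional and survive the planting of a clique. The main tool is a recursion that loses only a power of $\log k$ in the exponent.
\end{abstract}

\section{Introduction}

In the planted clique problem, a clique of size $k$ is added to a random graph $G(n,1/2)$ and has to be detected \cite{Jerrum,Kucera}. The largest clique that occurs by chance has about $2\log n$ vertices. Yet the known polynomial-time algorithms need $k=\Omega(\sqrt n)$ \cite{AKS}, and for much smaller $k$ the best known running time is $n^{O(\log n)}$. Feldman, Grigorescu, Reyzin, Vempala and Xiao \cite{FGRVX} explained this running time for a broad class of methods. They proved that statistical query algorithms need $n^{\Omega(\log n)}$ queries for the bipartite version of the problem. Lower bounds are also known for the Metropolis process \cite{Jerrum} and for semidefinite hierarchies \cite{FK,BHKKMP}.

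A statistical query algorithm sees only approximate averages, so that model says nothing about SAT solvers and integer programming solvers. These read the graph itself, derive constraints tailored to it, and reuse what they have derived. They may also use Gaussian elimination, the non-statistical technique singled out in \cite{FGRVX}. When such a solver reports that there is no $k$-clique, its run is a proof of that fact. A lower bound on proof size therefore bounds its running time, whatever heuristics guide it.

For planted cliques, the relevant proofs are those of \emph{weak} bounds. To tell the planted graph from the unplanted one, a solver only has to exclude cliques of the planted size, which may be far larger than the true clique number. The statement to be proved gets weaker as $k$ grows, and a proof can exploit this. Our subject is how little the slack helps.

\smallskip\noindent{\bf Refuting cliques.}
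Whether resolution needs length $n^{\Omega(k)}$ to refute a $k$-clique was asked in \cite{BGLR}. Atserias \cite{Atserias} recently obtained such a bound for specially constructed graphs. For random graphs, Atserias, Bonacina, de Rezende, Lauria, Nordstr\"om and Razborov \cite{ABRLNR} proved it for regular resolution, when $k$ is within a constant factor of the clique number. They left general resolution open. For general resolution there are exponential bounds on very dense random graphs \cite{BIS,Pang}, and bounds for the binary encoding \cite{LPRT}; these do not apply to the usual encoding on $G(n,1/2)$.

For cutting planes, de Rezende, Engstr\"om, Ghannane, Janett and Riazanov \cite{REGJR} proved an exponential bound for the binary encoding on dense random graphs. They name tree-like cutting planes in the usual encoding as a next target. One obstacle is that the natural two-party communication problem is easy \cite{Jukna}.

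The closest result with a large gap between $k$ and the clique number is that of de Rezende, Potechin and Risse \cite{RPR}. They prove an $n^{\Omega(\log n)}$ bound for $k\le n^{1/67}$ against Sherali--Adams with polynomially bounded coefficients. That system is incomparable with resolution.

We prove lower bounds with a superpolynomial gap between $k$ and the clique number, for a single system that contains both resolution and cutting planes. The constant-factor case of our theorem answers the question of \cite{ABRLNR} for edge densities at most $1/2$. At density $1/2$ we do not reach $k=n^{\Omega(1)}$, which is the range treated in \cite{FGRVX}. We obtain cliques of polynomial size only in denser graphs.

Section~\ref{sec:defs} defines the model and states the results. Section~\ref{sec:general} derives a lower bound from a mixing property of the graph, and Section~\ref{sec:random} establishes that property for random graphs. Section~\ref{sec:apps} applies the bound to standard proof systems and solvers.

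\section{Definitions and Overview}\label{sec:defs}

Logarithms are to base $2$ unless indicated, and $n$ is sufficiently large throughout.

\subsection{The Refutation Problem}

Let $G$ be a graph on a set $V$ of $n$ vertices. Two disjoint vertex sets are \emph{joined} if each vertex of one is adjacent to each vertex of the other. Fix arbitrary disjoint \emph{blocks} $V_1,\dots,V_k\subseteq V$, each of size at least $\lfloor n/k\rfloor$. A \emph{transversal} is a tuple $x\in V_1\times\dots\times V_k$, which we also regard as a set. We bound the cost of proving that no transversal is a clique. Any proof that $G$ has no $k$-clique establishes this in particular.

\subsection{Streaming Refutations}

\begin{definition}
A \emph{line of width $w$} consists of a transition function $\delta:[w]\times V\to[w]$, weights $f:[w]\times V\to\mathbb R$ and thresholds $\theta:[w]\to\mathbb R\cup\{\pm\infty\}$. On a transversal $x$, it starts in state $z_0=1$ and passes through the states $z_j=\delta(z_{j-1},x_j)$. The \emph{weight} of $x$ is $\sum_j f(z_{j-1},x_j)$. The line is \emph{satisfied} by $x$ if this weight is at least $\theta(z_k)$.
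\end{definition}

A linear inequality in the indicator variables of the vertices is a line of width $1$, and hence so is a clause. A linear equation modulo $m$ is a line of width $m$.

\begin{definition}
A line is an \emph{axiom} if every transversal satisfies it, or if there are distinct non-adjacent vertices $v,v'$ such that every transversal not containing both satisfies it. A \emph{streaming refutation} is a sequence of $M$ lines with two properties. First, each line is an axiom or is satisfied by every transversal that satisfies two specified earlier lines. Second, no transversal satisfies the last line. The \emph{size} of the refutation is $Mw$, where $w$ is the largest width of a line.
\end{definition}

Lines may be reused, may depend on $G$ in any way, and may have arbitrary real weights. Inferences need not be efficiently verifiable.

\subsection{Spread Families and Mixing}

Given a parameter $s$, call a vertex set \emph{small} if it has at most $s$ elements.

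\begin{definition}
A random set $y$ is \emph{$K$-spread} if $\Pr[A\subseteq y]\le K^{-|A|}$ for every set $A$. A family of sets is \emph{$K$-spread} if it supports a $K$-spread distribution. Otherwise it is \emph{$K$-thin}.
\end{definition}

A family containing $\emptyset$ is always spread, and the empty family is always thin. A $K$-thin family is $K'$-thin for all $K'\ge K$.

\begin{definition}\label{def:mixing}
$G$ is \emph{$(s,\Gamma)$-mixing} if the following holds for all $R,D\in[n^{0.98},n]$. Let $\mu$ be an $R$-spread and $\nu$ a $D$-spread distribution, on small subsets of two disjoint vertex sets. Assign to each $T$ in the support of $\nu$ an $(R/\Gamma)$-thin family $\cB_T$. Assign to each $y$ in the support of $\mu$ a $(D/\Gamma)$-thin family $\cD_y$. Then there are joined sets $y$ and $T$, in the respective supports, with $y\notin\cB_T$ and $T\notin\cD_y$.
\end{definition}

Mixing is preserved when edges are added to $G$ and when $\Gamma$ is increased. It is the only property of the graph that we use.

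\begin{theorem}\label{thm:general}
Let $b,h\ge1$ and $d\ge2$ be integers, and put
\[
q=2000(h+1),\qquad s=q^2bd,\qquad \Gamma=n^{1/q^2}.
\]
Suppose that $\Gamma\ge(16s^2\log n)^2$ and that $G$ is $(s,\Gamma)$-mixing. Then for every $k\le b\,d^h$, every streaming refutation has size at least $\frac13 n^{b/(2q)}$.
\end{theorem}

The proof walks from the last line to an axiom. It maintains a set of transversals that all violate the current line, together with a small clique called the \emph{core}. No vertex outside the core belongs to all of these transversals. At an axiom this is impossible.

Suppose we split the blocks into groups and maintain a product set, with a core in each group. The cores must form a clique together, so there can be only about $\log n$ nonempty ones in $G(n,1/2)$. This confines such an argument to small $k$. To get further, we \emph{compress} the core after merging a few groups. We replace a single position by a spread family of positions, and expose only the few vertices that they share. The other vertices stop counting against the clique, because they can be chosen again when a new neighbor arrives. Merging and compressing along a tree of depth $h$ handles $bd^h$ blocks, while only $O(bdh^2)$ vertices have to be held at a time.

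\subsection{Applications to Planted Cliques}

In the next two theorems, the stated event covers all choices of blocks and all graphs obtained by adding edges to $G$.

\begin{theorem}\label{thm:half}
There are constants $c,C>0$ with the following property. Let $0<p\le1/2$ and $\ell=\log_{1/p}n$. With probability $1-o(1)$ over $G\sim G(n,p)$, for every $k\ge\ell$ with $\ell\ge C\log^5(2k/\ell)$, every streaming refutation has size at least
\[
n^{\,c\,\ell/\log^5(2k/\ell)} .
\]
\end{theorem}

The clique number here is at most $2\ell+O(1)$ with high probability. Enumerating cliques then gives a refutation of size $n^{O(\ell)}$, so the exponent is optimal up to the factor $\log^5(2k/\ell)$. For $p=1/2$ the bound is
\begin{itemize}
\item superpolynomial for all $k\le2^{o(\log^{1/5}n)}$;
\item $n^{\Omega(\log n/(\log\log n)^5)}$ for $k\le(\log n)^{O(1)}$;
\item $n^{\Omega(\log n)}$ for $k=O(\log n)$.
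\end{itemize}

\begin{theorem}\label{thm:dense}
There are constants $c,\alpha_0>0$ with the following property. Let $\alpha=\alpha(n)\le\alpha_0$ satisfy $n^\alpha\ge\log^8n$. With probability $1-o(1)$ over $G\sim G(n,1-n^{-\alpha})$, for every $k\le n^{c\sqrt\alpha}$, every streaming refutation has size at least $2^{n^{\alpha/6}}$.
\end{theorem}

The clique number $\omega$ of this graph is $O(n^\alpha\log n)$. So for every constant $A$ there is a density at which proving that there is no clique of size $\omega^A$ takes exponential size. In the complement, this is a statement about independent sets in $G(n,n^{-\alpha})$.

\subsection{Related Techniques}

Discarding exceptional inputs line by line, in the order of the proof, comes from bottleneck counting \cite{HC} and dag-like lifting \cite{GGKS}. A multiparty form of the latter appears in \cite{GKMP}. Spread families are from \cite{ALWZ}, and their use in lifting is from \cite{LMMPZ}. Lemma~\ref{lem:closure} is the closure operation of the approximation method \cite{Razborov}, in Rossman's probabilistic form \cite{Rossman}. Our obstructions are related to the dangerous values of \cite{CFKMP} and the exceptional vertex sets of \cite{ABRLNR}. Section~\ref{sec:half} organizes a character expansion by vertex covers, as in \cite{RPR}. It then bounds an average correlation in terms of overlaps, as in \cite{FGRVX}. The new ingredient is the compression step of Lemma~\ref{lem:compress}, in a form that can be iterated.

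\section{Lower Bounds from Mixing}\label{sec:general}

In this section we prove Theorem~\ref{thm:general}. We use its notation, and put
\[
a=2qb,\qquad \Lambda=16s^2\log n\le\sqrt\Gamma .
\]

\subsection{Thin and Closed Families}

A \emph{$K$-cover} of a family $\cY$ is a family $\cC$ of nonempty sets with $\sum_{C\in\cC}K^{-|C|}\le1/4$, such that every member of $\cY$ contains a member of $\cC$. We always take each member of $\cC$ to lie inside some member of $\cY$. The next lemma holds for any $s\ge1$.

\begin{lemma}\label{lem:thin}
Let $K\ge1$.
\begin{enumerate}
\item[(a)] If $\mu$ is $R$-spread and $\cY$ is $K$-thin, then $\mu(\cY)<K/R$.
\item[(b)] A union of families that are $K_1,\dots,K_m$-thin is $(K_1+\dots+K_m)$-thin.
\item[(c)] A $K$-thin family of small sets has a $\Lambda K$-cover.
\item[(d)] Let $\cY$ be a $K$-spread family of small sets. Let $Z$ contain each vertex of $\bigcup\cY$ independently with probability at least $\Lambda/K$. Then $Z$ contains a member of $\cY$ with probability at least $1-(n+1)^{-2s}$.
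\end{enumerate}
\end{lemma}

\begin{proof}
If $\mu(\cY)\ge K/R$, then $\mu$ conditioned on $\cY$ is $K$-spread. This gives (a), and (b) follows.

For (c), the uniform distribution on a nonempty subfamily is never $K$-spread. So some nonempty $C$ lies in more than a $K^{-|C|}$ fraction of its members. Starting with the whole family, repeatedly choose such a $C$ and delete the members that contain it. The fractions deleted sum to at most $1+\ln((n+1)^s)\le\Lambda/4$. Hence $\sum(\Lambda K)^{-|C|}\le1/4$.

For (d), let $\mu$ be $K$-spread on $\cY$, and let $Z_0$ contain each vertex independently with probability $r=2s/K$. The variable $N=\sum_y\mu(y)r^{-|y|}\mathbf 1[y\subseteq Z_0]$ has mean $1$. With $y,y'$ independent samples from $\mu$,
\[
\E N^2=\E r^{-|y\cap y'|}\le\E_y\sum_{A\subseteq y}(rK)^{-|A|}\le\Bigl(1+\frac1{2s}\Bigr)^s<2 .
\]
Thus $\Pr[N>0]\ge1/2$. The set $Z$ dominates the union of $\lceil2s\log(n+1)\rceil$ independent copies of $Z_0$.
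\end{proof}

An \emph{up-set} is a family of subsets of $V$ that is closed under taking supersets. We think of its members as forbidden.

\begin{definition}
An up-set $\cB$ is \emph{$K$-closed on $U$ above $A$} if, for every small $W\supseteq A$ with $W\notin\cB$, the family
\[
\{\,y\subseteq U:\ y\text{ is small and }W\cup y\in\cB\,\}
\]
is $K$-thin. We omit ``above $A$'' when $A=\emptyset$.
\end{definition}

By Lemma~\ref{lem:thin}(b), the parameters $K$ add under unions of up-sets. Also, if $\cB$ is $K$-closed on $U$, then $\{W:W\cap U\in\cB\}$ is $K$-closed on $V$, because intersecting with $U$ preserves spreadness.

\begin{lemma}\label{lem:closure}
Let $Z\subseteq V$ be a random set with independent memberships, and let $\cA$ be an up-set. There is an up-set $\cB\supseteq\cA$ with $\Pr[Z\in\cB]\le\Pr[Z\in\cA]+n^{-s}$ that is $K$-closed on $U$ whenever $\Pr[v\in Z]\ge\Lambda/K$ for all $v\in U$.
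\end{lemma}

\begin{proof}
Start with $\cB=\cA$. While some small $W\notin\cB$ has $\Pr[W\cup Z\notin\cB]\le(n+1)^{-2s}$, add $W$ and its supersets to $\cB$. Each step raises $\Pr[Z\in\cB]$ by at most $(n+1)^{-2s}$, and there are at most $(n+1)^s$ steps. At the end, closedness follows from Lemma~\ref{lem:thin}(d).
\end{proof}

Note that $\emptyset\notin\cB$ whenever $\Pr[Z\in\cB]<1$. The next lemma is the only place where mixing is used.

\begin{lemma}\label{lem:exceptional}
Let $U_0,U\subseteq V$ be disjoint, $R\in[n^{0.98},n]$ and $D\in[n^{0.98},n/\Gamma]$. Let $\mu$ be an $R$-spread distribution on small subsets of $U_0$. For each $y$ in its support let $\cD_y$ be a $D$-thin family. Then there is an up-set $\cH$ with $\emptyset\notin\cH$ such that:
\begin{enumerate}
\item[(i)] whether $W\in\cH$ depends only on $W\cap U$, and $\cH$ is $\Gamma^2D$-closed on $V$;
\item[(ii)] the family of small subsets of $U$ that belong to $\cH$ has a $\Gamma^3D$-cover;
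\item[(iii)] if $T\subseteq U$ is small, $T\notin\cH$, and $\cY$ is $(R/\Gamma)$-thin, then some $y\notin\cY$ in the support of $\mu$ is joined to $T$ and has $T\notin\cD_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a small $T\subseteq U$ bad if the conclusion of (iii) fails for some $(R/\Gamma)$-thin family $\cB_T$. A $\Gamma D$-spread distribution on bad sets would contradict mixing. So the bad sets form a $\Gamma D$-thin family, which has a $\Lambda\Gamma D$-cover.

Let $Z$ contain each vertex of $U$ independently with probability $1/(\Lambda\Gamma D)$. It contains a bad set with probability at most $1/4$. Lemma~\ref{lem:closure} gives an up-set $\cB$ that contains the bad sets, omits $\emptyset$, and is $\Lambda^2\Gamma D$-closed on $U$. Put $\cH=\{W:W\cap U\in\cB\}$. Then (i) and (iii) hold. Closedness at $W=\emptyset$ and Lemma~\ref{lem:thin}(c) give (ii).
\end{proof}

\subsection{Strategies}

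Assume for contradiction that there is a refutation with $M$ lines of width at most $w$, where
\begin{equation}\label{eq:size}
S=Mw<\tfrac13n^{b/(2q)} .
\end{equation}
Append a dummy line $M+1$ of width $1$, with all weights zero.

For an interval $J\subseteq[k]$, write $V_J=\bigcup_{j\in J}V_j$. Call a subset of $V\setminus V_J$ \emph{foreign}, and an element of $\prod_{j\in J}V_j$ a \emph{$J$-transversal}. Running a line on a $J$-transversal from a given entry state produces an exit state and a weight. A \emph{task} is a triple $(i,z,z')$ consisting of a line and two of its states. There are at most $2S^2$ tasks.

A \emph{position} $\pi$ on $J$ consists of the following.
\begin{itemize}
\item A task $(i,z,z')$.
\item A nonempty \emph{support} $X(\pi)$ of $J$-transversals, each of which takes line $i$ from $z$ to $z'$. We write $\val(\pi)$ for the largest of their weights.
\item A \emph{core} $\sigma(\pi)\subseteq V_J$, which is a clique.
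\item An \emph{obstruction} $\cD(\pi)$, which is an up-set such that whether $W\in\cD(\pi)$ depends only on $W\setminus V_J$.
\end{itemize}
A foreign set $T$ is \emph{compatible} with $\pi$ if it is joined to $\sigma(\pi)$ and $T\notin\cD(\pi)$. Subsets of compatible sets are compatible. The position $\pi$ \emph{undercuts} a $J$-transversal $x$ if $x$ takes line $i$ from $z$ to $z'$ with weight at least $\val(\pi)$.

\begin{definition}\label{def:strategy}
An \emph{$(m,R,D,u)$-strategy} for $J$ is a finite set of positions on $J$ with these properties.
\begin{enumerate}
\item[(S1)] Each position has $|\sigma(\pi)|\le m$, and $\cD(\pi)$ is $D$-closed on $V\setminus V_J$ above $\sigma(\pi)$. Each vertex outside $\sigma(\pi)$ is omitted by some member of $X(\pi)$.
\item[(S2)] There is a \emph{start} position for line $M+1$. Its core is empty and $\emptyset$ is compatible with it.
\item[(S3)] Let $\pi$ be a position for line $i$. Let $i_1,i_2<i$ be lines, with entry states $z_1,z_2$. Let $T$ be compatible with $\pi$, with $|T|\le s-u$. Let $\cB$ be $R$-closed on $V_J$ above $T$, with $T\cup\sigma(\pi)\notin\cB$. Then there are $x\in X(\pi)$ and positions $\pi_1,\pi_2$ such that:
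\begin{itemize}
\item $\pi_e$ is for line $i_e$ with entry state $z_e$, and undercuts $x$;
\item $T$ is compatible with $\pi_1$ and with $\pi_2$;
\item $T\cup\sigma(\pi_1)\cup\sigma(\pi_2)\notin\cB$.
\end{itemize}
\end{enumerate}
\end{definition}

We call an application of (S3) a \emph{move}. A strategy remains valid if $m,D,u$ are increased or $R$ is decreased.

\begin{lemma}\label{lem:base}
A single block has a $(1,\,n^{0.999}/\Gamma,\,\Gamma^2n^{0.98},\,0)$-strategy.
\end{lemma}

\begin{proof}
Since $k\le s^{h+1}\le\Gamma^{h+1}$, each block $V_j$ has at least $n^{0.999}$ vertices. For each line $i\le M$, each entry state and each $v\in V_j$, take a position with support $\{v\}$, core $\{v\}$ and empty obstruction. A move from such a position keeps the vertex $v$.

The start position has support $V_j$ and empty core. Its obstruction is the up-set $\cH$ given by Lemma~\ref{lem:exceptional} for the uniform distribution on singletons of $V_j$, with $U=V\setminus V_j$, $R=n^{0.999}$, $D=n^{0.98}$ and all $\cD_y$ empty. To move from it, apply (iii) to the family of small $y\subseteq V_j$ with $T\cup y\in\cB$. This gives a vertex $v$ joined to $T$ with $T\cup\{v\}\notin\cB$. Take the two positions with core $\{v\}$.
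\end{proof}

\subsection{Merging Strategies}

\begin{lemma}\label{lem:merge}
Let $J$ be the union of consecutive disjoint intervals $J_1,\dots,J_t$, each with an $(m,R,D,u)$-strategy. If $t\le\Gamma$ and $4tD\le R$, then $J$ has a $(tm,\,R/\Gamma,\,\Gamma D,\,u+2tm)$-strategy.
\end{lemma}

\begin{proof}
A position on $J$ is a tuple $(\pi^1,\dots,\pi^t)$ of positions for the same line, subject to two conditions. The exit state of each is the entry state of the next. For each $g$, the union of the other cores is compatible with $\pi^g$. Its support is the product of the supports, and its core $\sigma$ is the union of the cores, which is a clique. Its obstruction is
\[
\{\,W:\ (W\setminus V_J)\cup\sigma\in\cD(\pi^g)\text{ for some }g\,\}.
\]
This is $tD$-closed on $V\setminus V_J$ above $\sigma$. A foreign $T$ is compatible with the tuple exactly when $T\cup(\sigma\setminus V_{J_g})$ is compatible with $\pi^g$ for every $g$. Properties (S1) and (S2) follow.

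For (S3), we move the intervals from left to right. An interval that has not yet moved \emph{holds} its old position, and one that has moved holds its two new positions. Let $W$ be the union of the cores of all held positions, so $|W|\le2tm$. Put $T_g=T\cup(W\setminus V_{J_g})$. We maintain the invariant that $T\cup W\notin\cB$ and that, for every $g$, the set $T_g$ is compatible with each position held by $J_g$. This holds initially.

To move $J_g$, let $\cB_g$ be the union of $\cB$ and the obstructions of all positions held by the other intervals. The cores of those positions lie in $T_g$. So $\cB_g$ is closed on $V_{J_g}$ above $T_g$, with parameter $R/\Gamma+2tD\le R$. By the invariant, $T\cup W\notin\cB_g$. Also $|T_g|\le s-u$.

Apply (S3) in $J_g$ to $T_g$ and $\cB_g$. As entry states use $z_1,z_2$ if $g=1$, and otherwise the exit states just obtained in $J_{g-1}$. The new cores are joined to $T_g$, and the new set $T\cup W$ is outside $\cB_g$. So the invariant is preserved.

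At the end, the invariant shows that the new positions for line $i_e$ form a position on $J$ with which $T$ is compatible. It undercuts the concatenation of the $t$ partial transversals obtained, because the states match and the weights add.
\end{proof}

\subsection{Compressing the Core}

\begin{lemma}\label{lem:compress}
Suppose $J$ has an $(s/2,R,D,u)$-strategy, where $u\ge a$, $\ n^{0.98}\Gamma^{q+4}\le R\le n$ and $n^{0.98}\le D\le n/\Gamma^{9q+5}$. Then $J$ has an $(a,\,R/\Gamma^{q+4},\,\Gamma^{9q+5}D,\,u)$-strategy.
\end{lemma}

\begin{proof}
Call the given positions \emph{inner}, and put
\[
R_1=R/\Gamma^{q+2},\qquad R_2=R/\Gamma^{q+4},\qquad D_2=\Gamma^{9q+4}D .
\]
We process the lines in the order $i=1,\dots,M+1$. Along the way we build up-sets $\cE_0\subseteq\cE_1\subseteq\cdots$ of forbidden cores, where $\cE_0$ is the empty family. An inner position for line $i$ is \emph{usable} if its core is not in $\cE_{i-1}$.

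\medskip\noindent{\bf A tree for each task.}
Fix a task for line $i$. The nodes of its tree are pairs $(\sigma,\rho)$ with $\sigma\subseteq V_J$ and $\rho$ foreign. The root is $(\emptyset,\emptyset)$. A node with $|\sigma|>a$ or $|\rho|>b$ is an \emph{overflow} and has no children.

For any other node, let $\Pi(\sigma,\rho)$ be the set of usable inner positions $\pi$ for the task such that $\sigma\subseteq\sigma(\pi)$ and $\rho$ is compatible with $\pi$. The \emph{petal} of such a position is $\sigma(\pi)\setminus\sigma$. Let $\cut(\sigma,\rho)$ be the least $v$ for which the petals of the positions with $\val(\pi)\le v$ form an $R_1$-spread family. If there is no such $v$, let it be $+\infty$. The node has two kinds of children.

\emph{First kind.} The petals of the positions with $\val(\pi)<\cut(\sigma,\rho)$ form an $R_1$-thin family. Fix a $\Gamma R_1$-cover of it. For each $C$ in this cover, $(\sigma\cup C,\rho)$ is a child.

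\emph{Second kind.} These exist only if the cut is finite. Fix an $R_1$-spread distribution $\mu$ on the petals of the positions of value at most the cut. For each $y$ in its support, fix such a position $\pi_y$ with petal $y$. Put $U=V\setminus(V_J\cup\rho)$ and
\[
\cD_y=\{\,T\subseteq U:\ T\text{ is small and }\rho\cup T\in\cD(\pi_y)\,\}.
\]
This family is $D$-thin, by (S1) applied at the small set $\rho\cup\sigma(\pi_y)$. Lemma~\ref{lem:exceptional}, with $U_0=V_J$, gives an up-set $\cH(\sigma,\rho)$ and a $\Gamma^3D$-cover of its small members inside $U$. For each $C$ in this cover, $(\sigma,\rho\cup C)$ is a child.

Give the node $(\sigma,\rho)$ the \emph{mass} $(\Gamma R_1)^{-|\sigma|}(\Gamma^3D)^{-|\rho|}$. The children of a node have at most half its mass in total. So each tree has total mass at most $2$.

\medskip\noindent{\bf Forbidding large cores.}
Let $Z$ contain each vertex of $V_J$ independently with probability $\Gamma/R$. Add to $\cE_{i-1}$ the sets $\sigma$ from all overflows with $|\sigma|>a$ in the trees for line $i$, together with their supersets. Apply Lemma~\ref{lem:closure} with $Z$, and call the result $\cE_i$. It is $(R/2)$-closed on $V_J$.

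Such an overflow has $|\rho|\le b$. So the ratio of $\Pr[\sigma\subseteq Z]$ to its mass is
\[
(\Gamma^2R_1/R)^{|\sigma|}(\Gamma^3D)^{|\rho|}\le\Gamma^{-qa}n^b=n^{-b}.
\]
By \eqref{eq:size}, for every $i$ we have
\[
\Pr[Z\in\cE_i]\le4S^2n^{-b}+(M+1)n^{-s}<1 .
\]
Hence $\emptyset\notin\cE_i$.

\medskip\noindent{\bf Forbidding large foreign parts.}
Now suppose all trees have been built. Let $Z'$ contain vertices independently, with probability $\Gamma/R_2$ in $V_J$ and $\Gamma/D_2$ elsewhere. Take the up-set generated by the sets $\sigma\cup\rho$, over all overflows with $|\rho|>b$ in all trees. Apply Lemma~\ref{lem:closure} with $Z'$, and call the result $\cG$. It is $R_2$-closed on $V_J$ and $D_2$-closed on $V\setminus V_J$.

Such an overflow has $|\sigma|\le a$. So the ratio of $\Pr[\sigma\cup\rho\subseteq Z']$ to its mass is
\[
(\Gamma^2R_1/R_2)^{|\sigma|}(\Gamma^4D/D_2)^{|\rho|}\le\Gamma^{4a-9qb}=n^{-b/q}.
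\]
By \eqref{eq:size}, $\Pr[Z'\in\cG]\le4S^2n^{-b/q}+n^{-s}<1$. Hence $\emptyset\notin\cG$.

\medskip\noindent{\bf The new positions.}
These are the nodes $(\sigma,\rho)$ that are not overflows and have a finite cut. The core is $\sigma$, which is a clique because it lies in an inner core. The support is $\bigcup_yX(\pi_y)$, so the value is at most $\cut(\sigma,\rho)$. The obstruction is
\[
\cH(\sigma,\rho)\ \cup\ \{\,W:\ (W\setminus V_J)\cup\sigma\in\cG\,\}.
\]
It is closed on $V\setminus V_J$ above $\sigma$, with parameter $\Gamma^2D+D_2\le\Gamma^{9q+5}D$.

A vertex outside $\sigma$ is omitted by some petal $y$, since $\mu$ is spread. It is then omitted by some member of $X(\pi_y)$. This proves (S1).

The inner start position is usable and has an empty petal at the root. So the root of the tree for line $M+1$ has a finite cut. As $\emptyset$ lies in neither $\cH(\emptyset,\emptyset)$ nor $\cG$, this root satisfies (S2).

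\medskip\noindent{\bf Moving.}
Let $(\sigma,\rho)$ be a new position for line $i$. Let $T$, $\cB$ and $(i_e,z_e)$ be as in (S3), with $\cB$ being $R_2$-closed on $V_J$ above $T$. The set $T\cup\sigma$ is small, and it lies in neither $\cB$ nor $\cG$. Therefore the family of small $y\subseteq V_J$ with $T\cup\sigma\cup y\in\cB\cup\cG$ is $2R_2$-thin, and $2R_2\le R_1/\Gamma$.

Since $T\setminus\rho\notin\cH(\sigma,\rho)$, Lemma~\ref{lem:exceptional}(iii) gives a petal $y$ outside this family that is joined to $T\setminus\rho$ and has $T\setminus\rho\notin\cD_y$. Recall that $\rho$ is compatible with $\pi_y$ and that $T$ is joined to $\sigma$. It follows that $T$ is compatible with $\pi_y$. Moreover $T\cup\sigma(\pi_y)$ lies outside
\[
\cB'=\cB\cup\cG\cup\{W:W\cap V_J\in\cE_{i-1}\},
\]
because $\pi_y$ is usable. This up-set is closed on $V_J$ above $T$, with parameter $2R_2+R/2\le R$.

Make an inner move from $\pi_y$ with $T$ and $\cB'$. It returns $x\in X(\pi_y)$ and inner positions $\pi_1,\pi_2$, with cores $\tau_1,\tau_2$, such that $T\cup\tau_1\cup\tau_2\notin\cB'$. Since $i_e\le i-1$, we have
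\begin{equation}\label{eq:safe}
\tau_e\notin\cE_{i_e}\qquad\text{and}\qquad T\cup\tau_e\notin\cG .
\end{equation}
In particular, $\pi_e$ is usable.

For each $e$, descend the tree for the task of $\pi_e$ from its root, through nodes $(\sigma',\rho')$ with $\sigma'\subseteq\tau_e$ and $\rho'\subseteq T$. By \eqref{eq:safe}, no such node is an overflow. At each of them, $\pi_e\in\Pi(\sigma',\rho')$. There are three cases.
\begin{itemize}
\item If $\val(\pi_e)<\cut(\sigma',\rho')$, then $\tau_e\setminus\sigma'$ contains a member of the first cover. Go to that child.
\item Otherwise the cut is finite. If $T\setminus\rho'\in\cH(\sigma',\rho')$, then $T\setminus\rho'$ contains a member of the second cover. Go to that child.
\item Otherwise stop.
\end{itemize}
Each step enlarges $\sigma'\cup\rho'$, so the descent stops, and it does so at a new position. This position has the same task as $\pi_e$ and value at most $\val(\pi_e)$. Hence it undercuts $x$.

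Its core lies in $\tau_e$, so it is joined to $T$. By the stopping rule and \eqref{eq:safe}, $T$ is outside its obstruction. Finally, the two new cores lie in $\tau_1\cup\tau_2$, so their union with $T$ is outside $\cB$. This proves (S3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Divide $[k]$ into at most $d^h$ intervals of at most $b$ blocks each. Lemmas~\ref{lem:base} and~\ref{lem:merge} give each interval an $(a,\,n^{0.999}/\Gamma^2,\,\Gamma^3n^{0.98},\,2a)$-strategy. Now perform $h$ rounds. In each round, merge groups of at most $d$ consecutive intervals by Lemma~\ref{lem:merge}, and then apply Lemma~\ref{lem:compress}.

A round divides $R$ by $\Gamma^{q+5}$, multiplies $D$ by $\Gamma^{9q+6}$, and adds at most $2da$ to $u$. Since $\Gamma^{10q(h+1)}=n^{0.005}$, at all times
\[
n^{0.994}\le R\le n,\qquad n^{0.98}\le D\le n^{0.985},\qquad u\le2da(h+1)\le s .
\]
Merged cores have size at most $da\le s/2$, and $b,d\le s\le\Gamma\le n^{10^{-6}}$. So the hypotheses of both lemmas hold in every round. We obtain a strategy for $[k]$ in which moves with $T=\emptyset$ and $\cB$ empty are always allowed.

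Move from the start position with $i_1=i_2=M$, using entry state $1$ here and below. This gives a position for line $M$, and every transversal in its support violates that line.

Suppose we are at a position $\pi$ whose support violates line $i$, and that line $i$ was inferred from lines $i_1,i_2$. A move gives $x\in X(\pi)$ and positions $\pi_1,\pi_2$. The transversal $x$ violates line $i$, so it violates line $i_e$ for some $e$. Every member of $X(\pi_e)$ reaches the same final state of that line as $x$, with no greater weight. So all of them violate line $i_e$, and we continue from $\pi_e$.

The line index decreases, so we arrive at an axiom. All transversals in the support violate it, and hence all contain the same two non-adjacent vertices. By (S1) both vertices lie in the core. The core is a clique, which is a contradiction. \qed

\section{Mixing of Random Graphs}\label{sec:random}

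\subsection{Density at Most One Half}\label{sec:half}

Fix $0<p\le1/2$. Call $G$ \emph{typical} if every set $A$ of at most $\log n$ vertices has $p^{|A|}n\pm n^{2/3}$ common neighbors. By Hoeffding's inequality and a union bound, $G(n,p)$ is typical with probability $1-o(1)$. Put $\chi(v,v')=\mathbf 1[vv'\text{ is an edge}]-p$, including when $v=v'$.

We first bound the bias of a bipartite pattern in terms of its matching number.

\begin{lemma}\label{lem:pattern}
Let $G$ be typical and $m,m'\le\frac1{24}\log n$. Let $\mu$ and $\nu$ be nonnegative measures on $m$-tuples and $m'$-tuples of distinct vertices, respectively. Suppose that under each of them, prescribing any $j\ge0$ coordinates leaves mass at most $n^{-39j/40}$. If $H\subseteq[m]\times[m']$ has matching number $c$, then
\[
\Bigl|\sum_{x,y}\mu(x)\nu(y)\prod_{(i,j)\in H}\chi(x_i,y_j)\Bigr|\le n^{-c/40}.
\]
\end{lemma}

\begin{proof}
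Write $\epsilon=1/40$. By K\H{o}nig's theorem, $H$ has a vertex cover consisting of $I\subseteq[m]$ and $I'\subseteq[m']$, with $|I|+|I'|=c$, such that the elements $j\in I'$ have distinct neighbors $i_j\notin I$. By symmetry, assume $|I'|\ge c/2$.

Let $N_j$ be the set of neighbors of $j\in I'$ outside $I$. For $\xi\in V^I$ and $\zeta\in V^{I'}$ put
\[
F(\xi,\zeta)=\sum_{x:\,x_I=\xi}\mu(x)\prod_{j\in I'}\prod_{i\in N_j}\chi(x_i,\zeta_j).
\]
The remaining factors depend only on $x_I$ and $y$, and are bounded by $1$ in absolute value. So the quantity in the lemma is at most $n^{\epsilon|I'|}\sum_\xi\E_\zeta|F(\xi,\zeta)|$, with $\zeta$ uniform.

For tuples $x,x'$ and a uniform vertex $v$, consider $\E_v\prod_{i\in N_j}\chi(x_i,v)\chi(x'_i,v)$. Each vertex among the $x_i$ and $x'_i$ contributes a factor $\chi$ or $\chi^2$. That factor is affine in the corresponding edge indicator, with coefficients of total absolute value at most $2$. By typicality, replacing the indicators by independent variables of mean $p$ changes the expectation by at most $2^{2m}n^{-1/3}\le n^{-1/4}$. If $x'_{i_j}$ does not occur in $x$, the expectation after this replacement is $0$. Therefore
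\begin{align*}
\E_\zeta F(\xi,\zeta)^2
&\le\sum_{x,x':\,x_I=x'_I=\xi}\mu(x)\mu(x')\prod_{j\in I'}\bigl(n^{-1/4}+\mathbf 1[x'_{i_j}\in x]\bigr)\\
&\le n^{-2(1-\epsilon)|I|}\bigl(n^{-1/4}+mn^{\epsilon-1}\bigr)^{|I'|}
\ \le\ n^{-2(1-\epsilon)|I|-|I'|/5}.
\end{align*}
The second inequality follows by expanding the product and summing over $x'$ first. It uses that the $i_j$ are distinct and lie outside $I$.

Take square roots and sum over the $n^{|I|}$ values of $\xi$. The resulting bound is $n^{\epsilon c-|I'|/10}\le n^{-c/40}$.
\end{proof}

For disjoint sets $Y,T$, let $L(Y,T)=p^{-|Y||T|}\mathbf 1[Y\text{ and }T\text{ are joined}]$.

\begin{lemma}\label{lem:density}
Let $G$ be typical and $Q=p^{-10s}\le n^{1/100}$. Let $Y$ and $T$ be $n^{39/40}$-spread random subsets of two disjoint vertex sets, each of size at most $2s$. Let $E$ be an event of probability $\beta$, with $(Y,E)$ independent of $T$. Then
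\[
\bigl|\E[\mathbf 1_E\,L(Y,T)]-\beta\bigr|\le\sum_{c\ge1}Q^c\min\{\beta,n^{-c/40}\}.
\]
\end{lemma}

\begin{proof}
List each set in a fixed vertex order, and split the expectation according to the two sizes. There are at most $2^{4s}$ pairs of sizes. For each pair, expand
\[
L=\prod_{i,j}\bigl(1+\chi(Y_i,T_j)/p\bigr)=\sum_Hp^{-|H|}\prod_{(i,j)\in H}\chi(Y_i,T_j).
\]
The terms with $H=\emptyset$ contribute $\beta$ in total.

A graph $H$ of matching number $c$ has a vertex cover of size $c$. So it has at most $2sc$ edges, and there are at most $(4s)^c2^{2sc}\le2^{4sc}$ such graphs. By Lemma~\ref{lem:pattern}, each contributes at most $p^{-2sc}\min\{\beta,n^{-c/40}\}$ in absolute value. Finally, $2^{4s}\,2^{4sc}\,p^{-2sc}\le Q^c$.
\end{proof}

\begin{lemma}\label{lem:mixhalf}
Let $G$ be typical and $\Lambda=16s^2\log n$. If $\Lambda p^{-500s}\le\Gamma\le\sqrt n$, then $G$ is $(s,\Gamma)$-mixing.
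\end{lemma}

\begin{proof}
Use the notation of Definition~\ref{def:mixing}, and draw $y\sim\mu$ and $T\sim\nu$ independently. Put $Q=p^{-10s}$, so that $2^{10}\le Q\le n^{1/100}$. Define $\eta\in(0,1)$ by $n^\eta=(2Q)^{40}$. Lemma~\ref{lem:density} gives $\E L(y,T)\ge1/2$. Since $\min\{\beta,n^{-c/40}\}\le\beta^{1-\eta}(2Q)^{-c}$, it also gives, under its hypotheses,
\begin{equation}\label{eq:event}
\E[\mathbf 1_E\,L(Y,T)]\le2\beta^{1-\eta}.
\end{equation}

Put $\mu_T(C)=\E_y\bigl[L(y,T)\mathbf 1[C\subseteq y]\bigr]$, and let $y'$ be an independent copy of $y$. The set $y\cup y'$ is $(R/2)$-spread, and $\Pr[|y\cap y'|=i]\le(s/R)^i$. On that event,
\[
L(y,T)L(y',T)\le p^{-is}L(y\cup y',T).
\]
Hence, by \eqref{eq:event}, for $j\ge1$,
\[
\E_T\sum_{|C|=j}\mu_T(C)^2
=\E\Bigl[\tbinom{|y\cap y'|}{j}L(y,T)L(y',T)\Bigr]
\le2\sum_{i\ge j}\Bigl(\frac{2s\,p^{-s}n^\eta}{R}\Bigr)^i
\le4\Bigl(\frac{Qn^\eta}{R}\Bigr)^j .
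\]

By Lemma~\ref{lem:thin}(c), the small members of $\cB_T$ have a cover with at most $(\Lambda R/\Gamma)^j$ sets of each size $j$. Also $\Gamma/\Lambda\ge Q^{50}\ge100\,Qn^\eta$. By Cauchy--Schwarz,
\[
\E\bigl[L(y,T)\mathbf 1[y\in\cB_T]\bigr]\le\sum_{j\ge1}2\Bigl(\frac{\Lambda Qn^\eta}{\Gamma}\Bigr)^{j/2}\le\frac29 .
\]
The same bound holds for the event $T\in\cD_y$, by symmetry. Since $1/2>4/9$, some pair has $L(y,T)>0$ and avoids both events.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Assume that $G$ is typical. Take $d=2$, and let $h$ be the least positive integer with $2^h\ge4000\,q^4k/\ell$, where $q=2000(h+1)$. Then $q=O(\log(2k/\ell))$, so a large enough $C$ ensures $\ell\ge4000\,q^5$.

Put $b=\lfloor\ell/(2000q^4)\rfloor$. Then $b\ge\ell/(4000q^4)\ge q$ and $b2^h\ge k$. Moreover $s=2q^2b\le\ell/(1000q^2)$, which gives $p^{-500s}\le\sqrt\Gamma$. Since $q^4\le\ell\le\log n$, we have $\Gamma\ge2^{\sqrt{\log n}}\ge\Lambda^2$.

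By Lemma~\ref{lem:mixhalf}, $G$ is $(s,\Gamma)$-mixing, and hence so is every graph obtained from it by adding edges. Theorem~\ref{thm:general} gives size at least $\frac13n^{b/(2q)}\ge n^{\ell/(12000q^5)}$.
\end{proof}

\subsection{Dense Graphs}

When $p$ is close to $1$, sets of polynomial size are joined with constant probability, and a simpler argument suffices.

\begin{lemma}\label{lem:mixdense}
Let $0<p<1$ and $t=\lceil4s\,p^{-s^2}\log n\rceil$. If $4st^2\le\Gamma\le\sqrt n$, then $G(n,p)$ is $(s,\Gamma)$-mixing with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Fix pairwise disjoint small sets $y_1,\dots,y_t,T_1,\dots,T_t$. The $t^2$ events that $y_i$ is joined to $T_j$ are independent, and each has probability at least $p^{s^2}$. So all of them fail with probability at most $e^{-4st\log n}$. There are at most $(n+1)^{2st}$ choices of the sets. Thus, with probability $1-o(1)$, every choice includes a joined pair.

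Assume this, and let $\mu,\nu$ be as in Definition~\ref{def:mixing}. Draw $t$ independent samples from each. They are pairwise disjoint with probability at least $1-t^2s\,n^{-0.98}\ge1/2$. Hence a single pair $(y,T)$ is joined with probability at least $1/(2t^2)\ge2/\Gamma$. By Lemma~\ref{lem:thin}(a), each of the events $y\in\cB_T$ and $T\in\cD_y$ has probability less than $1/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $h+1=\lfloor1/(2000\sqrt{3\alpha})\rfloor$. If $\alpha_0$ is small, then $h\ge1$ and $h+1\ge1/(7000\sqrt\alpha)$. Also $q\le(3\alpha)^{-1/2}\le\sqrt{\log n}\le n^{\alpha/16}$.

Take $b=d=\lfloor n^{\alpha/4}/q\rfloor$, which is at least $n^{\alpha/6}$. Then $s\le n^{\alpha/2}$, so $p^{-s^2}\le4$ and $t\le17s\log n$. Further,
\[
\Gamma\ge n^{3\alpha}\ge256\,s^4\log^2n=\Lambda^2\ge4st^2 .
\]
Lemma~\ref{lem:mixdense} and Theorem~\ref{thm:general} therefore apply. They cover all $k\le d^{h+1}$, and $d^{h+1}\ge n^{\sqrt\alpha/42000}$. The size bound is $\frac13n^{b/(2q)}\ge2^b\ge2^{n^{\alpha/6}}$.
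\end{proof}

\section{Applications to Proof Systems and Solvers}\label{sec:apps}

\subsection{Resolution and Cutting Planes}

The usual integer program for a $k$-clique has variables $\xi_v\in\{0,1\}$, the constraint $\sum_v\xi_v\ge k$, and the constraint $\xi_v+\xi_{v'}\le1$ for each non-edge. Evaluated at the indicator vector of a transversal, each constraint is an axiom in our sense. The same is true of the clauses of the block encoding in \cite{BIS,ABRLNR}. For the encoding with variables $\xi_{v,j}$, meaning that $v$ is the $j$th vertex of the clique, substitute $\xi_v$ when $v\in V_j$ and $0$ otherwise.

A resolution step is a sound inference from at most two lines of width $1$. So is a step of cutting planes, even in its semantic form \cite{FHL}.

\begin{corollary}
The bounds of Theorems~\ref{thm:half} and~\ref{thm:dense} hold for the length of general resolution refutations of the two clausal encodings. They hold for the length of semantic cutting planes refutations of all three encodings, with arbitrary real coefficients.
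\end{corollary}

\subsection{Parity Reasoning and Decision Diagrams}

The disjunction of a clause, one linear inequality and $r$ linear equations modulo $m$ is a line of width $2m^r$. Thus the bounds persist for proofs that mix these forms of reasoning, including Gaussian elimination, provided $m^r$ is at most a small power of the bound. For $G(n,1/2)$ and polylogarithmic $k$, this allows $(\log n)^{2-o(1)}$ parities in each line.

Next, fix any order of the variables $\xi_v$ and choose the blocks to be consecutive in that order. An ordered binary decision diagram with $w$ nodes then defines a line of width at most $w$. So the bounds apply, up to a square root, to the total size of OBDD refutations \cite{AKV} in any fixed order.

\subsection{Exact Solvers on Planted Instances}

Consider a branch-and-cut algorithm that branches on variables and adds split cuts, which include Gomory--Chv\'atal and lift-and-project cuts. An inequality derived at a node gives a line of width $2$, stating that either a branching decision fails or the inequality holds. A split cut follows, over integer points, from two inequalities valid for the current linear program (see \cite{Dash}). Each of these is a nonnegative combination of $O(n)$ constraints. The two branches at a node are combined by one further inference.

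So a run with $N$ nodes and cuts in total yields a streaming refutation of size $N\cdot n^{O(1)}$. To prove that a clique of size $k$ is maximum, the solver must refute the existence of a clique of size $k+1$. Since our theorems allow added edges, we obtain the following.

\begin{corollary}
Let $2\log n\le k\le2^{o(\log^{1/5}n)}$. With probability $1-o(1)$, every such solver needs $n^{\omega(1)}$ steps to rule out a $k$-clique in $G(n,1/2)$. It also needs $n^{\omega(1)}$ steps to certify that a $k$-clique planted in $G(n,1/2)$ is maximum.
\end{corollary}

These are bounds on certification, and they do not constrain a heuristic that finds the clique without proving anything. The main remaining question is whether a superpolynomial bound holds at density $1/2$ for $k=n^{\Omega(1)}$. Our recursion cannot give this as it stands. It would have depth $\Omega(\log n/\log\log n)$, and the cores held at the different levels would no longer fit in a clique.

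\end{document}
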